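\documentclass[12pt]{article}
\usepackage[cm]{fullpage}
\usepackage[small]{titlesec}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]

\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}

\begin{document}

\begin{center}
{\large\bf A singly exponential bound for the degree of Fano manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

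\begin{abstract}
{\footnotesize We prove that every $n$-dimensional Fano manifold satisfies $\alpha(X)\ge (n+1)^{-3n}$ and $(-K_X)^n\le (n+1)^{3n^2+n}$. The second estimate replaces the doubly exponential bound of Koll\'ar-Miyaoka-Mori. Both are optimal up to a factor $O(\log n)$ in the exponent. The main step is to show that a lower bound for the algebraic counterpart of Perelman's entropy gives an explicit lower bound for the $\alpha$-invariant. We also obtain explicit estimates for Betti numbers, K\"ahler-Ricci solitons, singular Fano varieties and Fano fibrations over curves.}
\end{abstract}

\section{Introduction}

A Fano manifold is a complex projective manifold $X$ with $-K_X$ ample. Its basic numerical invariant is the degree $(-K_X)^n$, where $n=\dim X$. An upper bound for the degree in terms of $n$ implies that Fano manifolds of dimension $n$ form finitely many deformation families, and it controls their topology. Let
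$$V_n=\sup\{(-K_X)^n~|~X\text{ is a Fano manifold of dimension }n\}.$$

For Picard number one, Nadel \cite{N} and Campana \cite{C} obtained bounds of the form $n^{O(n)}$. Koll\'ar-Miyaoka-Mori \cite{KMM} proved that $V_n<\infty$ by smoothing chains of rational curves. Their bound is doubly exponential: its logarithm grows like $2^n$, up to polynomial factors. In the other direction, Debarre used iterated projective bundles to show that $V_n^{1/n}$ grows faster than any polynomial. We refer to \cite[Chapter 5]{D} for these results. Birkar \cite{B1} extended boundedness to $\epsilon$-log canonical Fano varieties and bounded their $\alpha$-invariants from below, with constants that are not explicit. For singular varieties doubly exponential degrees do occur, already among Gorenstein weighted projective spaces \cite{Ni}.

This leaves the question of whether $V_n$ grows singly or doubly exponentially. To our knowledge, all previous upper bounds valid for arbitrary Fano manifolds are at least doubly exponential. Our main result answers the question.

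\begin{theorem}\label{main1}
Let $n\ge1$.
\begin{enumerate}
\item Every Fano manifold $X$ of dimension $n$ satisfies
$$\alpha(X)\ge (n+1)^{-3n},\qquad (-K_X)^n\le (n+1)^{3n^2+n}.$$
\item There is a Fano manifold $X$ of dimension $n$ with
$$\alpha(X)\le n\,2^{-n/4},\qquad (-K_X)^n\ge 2^{n^2/4}.$$
\end{enumerate}
In particular, $\log V_n=n^{2+o(1)}$.
\end{theorem}

Part (2) is a computation with examples of Debarre's type, and the content of the theorem is part (1). We do not decide whether the remaining factor $\log n$ between the exponents can be removed.

Our starting point is the work of Guo-Phong-Song-Sturm \cite{GPSS}. Their idea is that algebraic geometry supplies a lower bound for Perelman's entropy depending only on $n$, and that this one bound controls the other invariants of a K\"ahler-Ricci soliton. They derive the entropy bound from Birkar's bound for $\alpha(X)$. We also make the entropy the controlling quantity, but we estimate it directly and then recover $\alpha(X)$ from it.

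To do so we use the algebraic form of the entropy. Let $X$ be a $\mathbb Q$-Fano variety, that is, a projective variety with klt singularities and $-K_X$ ample. For a prime divisor $E$ on a resolution $\pi:Y\to X$, let $A(E)$ be its log discrepancy and put
$$\nu_E(t)=(-K_X)^n-\vol(-\pi^*K_X-tE),\qquad t\ge0.$$

\begin{definition}
The weighted volume and the truncated volume of $X$ are
$$\mathbb W(X)=\inf_{E,\ s>0}\ \int_0^\infty e^{s(A(E)-t)}\,d\nu_E(t),\qquad \nu(X)=\inf_E\ \nu_E(A(E)).$$
\end{definition}

Up to normalization, $\mathbb W$ is the invariant studied by Han-Li \cite{HL} and Sun-Zhang \cite{SZ}. For smooth $X$, its logarithm computes the supremum of Perelman's $\mu$-functional over the K\"ahler metrics in $c_1(X)$, again up to normalization \cite{DS,HL}. This interpretation is not needed in the proofs.

\begin{theorem}\label{main2}
Let $X$ be a $\mathbb Q$-Fano variety of dimension $n$. Then $\nu(X)\le \mathbb W(X)\le 2e^n\nu(X)$, and
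\begin{equation}\label{key}
\alpha(X)\ge \frac{\nu(X)}{n(n+1)^{n+1}}.
\end{equation}
If $X$ is smooth and $|-mK_X|$ is base point free for an integer $m\geq 1$, then $\nu(X)\ge m^{-n}$.
\end{theorem}

The last assertion is a count of jets. J. Zhang \cite{Zh} has used effective very ampleness in a similar way to bound the weighted volume of K\"ahler-Ricci shrinkers from below. The new step is \eqref{key}. Given a very singular divisor $D$, we add two linear systems: the sections vanishing to high order at a general point, and the sections vanishing along a small multiple of $D$. The sum has very small codimension, but the connectedness principle forces it to remain singular, and so $\nu(X)$ is small. The closest earlier statement we know is Zhuang's uniform Izumi inequality for klt singularities \cite[Lemma 3.4]{Zu}, where the normalized volume plays the role of $\nu(X)$.

Theorem \ref{main1} has the following consequences. Bounds as in (3), with constants that are not explicit, were proved in \cite{GPSS}; see Li-Zhang \cite{LZ} for the scalar curvature of noncompact shrinkers.

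\begin{corollary}\label{main3}
Let $X$ be a Fano manifold of dimension $n$.
\begin{enumerate}
\item There is a K\"ahler metric $\omega\in c_1(X)$ with $Ric(\omega)\ge (n+1)^{-3n}\omega$.
\item Every Betti number of $X$ is at most $(n+1)^{3n^2+5n}$.
\item If $g$ is a K\"ahler metric on $X$ with $Ric(g)+\nabla^2f=\frac12g$, and $R$ is its Riemannian scalar curvature, then
$$R+|\nabla f|^2\le n(n+1)^{3n},\qquad \mathrm{diam}(X,g)\le 20n+4\sqrt n\,(n+1)^{3n/2}.$$
\end{enumerate}
\end{corollary}

In Section 3 we treat singular Fano varieties, for which the bounds are polynomial in the Cartier index and the inverse local volume. We also bound the multiplicities of the fibers of a Fano fibration over a curve.

\section{Proof of Theorem \ref{main1}}

In this section $L=-K_X$ and $R_k=H^0(X,kL)$, where $kL$ is always assumed to be Cartier.

\begin{definition}
The log canonical threshold of a nonzero ideal sheaf $\fa$ on a klt variety is
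$$\lct(\fa)=\inf_E \frac{A(E)}{\ord_E\fa}.$$
The same formula defines $\lct(D)$ for an effective $\mathbb Q$-Cartier divisor $D$. The threshold along a closed subset, such as $\lct_z$ at a point $z$, is the infimum over those $E$ whose center meets that subset. For a $\mathbb Q$-Fano variety,
$$\alpha(X)=\inf\{\lct(D)~|~0\le D\sim_{\mathbb Q}L\}.$$
\end{definition}

Each threshold, when finite, is computed by a divisor on any given log resolution. For smooth $X$, Demailly \cite[Appendix A]{CS} showed that $\alpha(X)$ agrees with Tian's invariant \cite{T}.

We write $\cF_E^{t}R_k=\{s\in R_k~|~\ord_Es\ge t\}$, so that
\begin{equation}\label{nulimit}
\nu_E(t)=\lim_{k\to\infty}\frac{n!}{k^n}\dim \big(R_k/\cF_E^{kt}R_k\big).
\end{equation}
When $E$ is the exceptional divisor of the blow-up of a smooth point $x$, we write $\cF_x$ and $\nu_x$. In this case $A(E)=n$ and $\nu_x(t)\le t^n$. In particular $\nu(X)\le n^n$.

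We shall use the following known results. The first is due to Angehrn-Siu \cite{AS}. For the other two, see \cite[Theorem 5.1.17, Example 5.1.18 and Proposition 9.5.13]{La}.

\begin{theorem}\label{known}
Let $M$ be an ample line bundle on a projective manifold $X$ of dimension $n$, and let $z\in X$.
\begin{enumerate}
\item $K_X+jM$ is base point free for every integer $j>n(n+1)/2$.
\item If the Seshadri constant satisfies $\epsilon(M,z)>n+s$, then $K_X+M$ generates $s$-jets at $z$. If $mM$ is base point free, then $\epsilon(M,z)\ge1/m$.
\item $\lct_z(D)\ge1/\mult_zD$ for every effective divisor $D$ defined near $z$.
\end{enumerate}
\end{theorem}

We begin with the lower bound for the entropy. This is the only place where the proof of Theorem \ref{main2} uses smoothness.

\begin{lemma}\label{jets}
If $X$ is a Fano manifold and $mL$ is base point free, then $\nu(X)\ge m^{-n}$.
\end{lemma}

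\begin{proof}
Let $k\ge mn$. By Theorem \ref{known}(2), $kL=K_X+(k+1)L$ generates jets of order $\lfloor k/m\rfloor-n<k$ at every point $z$. Hence
\begin{equation}\label{jetcount}
\dim \big(R_k/\cF_z^kR_k\big)\ge\binom{\lfloor k/m\rfloor}{n}.
\end{equation}
Given $E$, choose $z$ in its center. Theorem \ref{known}(3) gives $\ord_Es\le A(E)\mult_zs$, and so $\cF_E^{kA(E)}R_k\subset \cF_z^kR_k$. Now \eqref{nulimit} and \eqref{jetcount} give $\nu_E(A(E))\ge m^{-n}$.
\end{proof}

The next lemma is where the Fano condition enters. At a smooth point it is the subadditivity theorem of Demailly-Koll\'ar \cite{DK}. In the global form below, the two ideals may attain their thresholds at different points. A related convexity property for filtrations is proved in \cite{BLXZ}. We state a relative version for use in Section 3; in this section $Z$ will be a point.

\begin{lemma}\label{sum}
Let $\phi:X\to Z$ be a projective morphism with $\phi_*\cO_X=\cO_Z$, where $X$ is klt and $L=-K_X$ is $\phi$-ample. Let $k\ge0$, and let $\fa_1,\fa_2$ be nonzero ideal sheaves such that $\fa_i\otimes\cO_X(kL)$ is generated by sections over $Z$. Fix $p\in Z$, take all thresholds along $\phi^{-1}(p)$, and suppose that $\lambda_i=\lct(\fa_i)$ are finite with $k(\lambda_1+\lambda_2)<1$. Then
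$$\lct(\fa_1+\fa_2)\le\lambda_1+\lambda_2.$$
\end{lemma}

\begin{proof}
Put $\lambda=\lambda_1+\lambda_2$. Let $\pi:Y\to X$ be a common log resolution of $\fa_1$, $\fa_2$ and $\fa_1+\fa_2$. Let $h=\phi\circ\pi$ and $\fa_i\cO_Y=\cO_Y(-G_i)$. Define $\Gamma$ by
$$K_Y+\Gamma=\pi^*K_X+\lambda_1G_1+\lambda_2G_2.$$
Then
$$-(K_Y+\Gamma)=(1-k\lambda)\pi^*L+\lambda_1(k\pi^*L-G_1)+\lambda_2(k\pi^*L-G_2)$$
is nef and big over $Z$. Write $\lfloor\Gamma\rfloor=S-P$, where $S$ and $P$ are effective without common components. The divisor $P$ is $\pi$-exceptional. Kawamata-Viehweg vanishing gives $R^1h_*\cO_Y(P-S)=0$, so $\cO_Z=h_*\cO_Y(P)$ surjects onto $h_*\cO_S(P)$. It follows that $S\cap h^{-1}(p)$ is connected. This is the Koll\'ar-Shokurov connectedness principle \cite[Theorem 17.4]{K1}.

For a prime divisor $E\subset Y$ write $g_i(E)=\ord_E\fa_i$. Then $E$ is a component of $S$ exactly when
\begin{equation}\label{inS}
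A(E)\le\lambda_1g_1(E)+\lambda_2g_2(E).
\end{equation}
Suppose that the lemma fails. Then every $E$ meeting $h^{-1}(p)$ satisfies
\begin{equation}\label{fails}
A(E)>\lambda\min\{g_1(E),g_2(E)\}.
\end{equation}
By \eqref{inS} and \eqref{fails}, each component of $S$ meeting $h^{-1}(p)$ has $g_1\ne g_2$. Let $S_1$ be the union of those with $g_1>g_2$, and $S_2$ the union of those with $g_2>g_1$.

A divisor computing $\lambda_1$ meets $h^{-1}(p)$ and has $A(E)=\lambda_1g_1(E)$. It lies in $S$ by \eqref{inS}, and in $S_1$ by \eqref{fails}. Thus $S_1$ meets $h^{-1}(p)$, and by symmetry so does $S_2$.

Finally, the ideal $\cO_Y(-G_1)+\cO_Y(-G_2)$ is invertible. Near each point of $Y$ we therefore have either $G_1\le G_2$ or $G_2\le G_1$. Hence $S_1\cap S_2=\emptyset$, which contradicts connectedness.
\end{proof}

We also need one half of \eqref{nulimit} to be uniform in $E$. The argument is the one used by Blum-Jonsson \cite{BJ} for expected vanishing orders.

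\begin{lemma}\label{uniform}
For each $\mathbb Q$-Fano variety $X$ there is a constant $C_X$ such that, for all $E$, $t\geq 0$ and $k>0$,
$$\dim\big(R_k/\cF_E^{kt}R_k\big)\ge \frac{k^n}{n!}\,\nu_E(t)-C_Xk^{n-1}.$$
\end{lemma}

\begin{proof}
Fix a flag at a smooth point of $X$, and let $\Delta\subset\mathbb R^n$ be the Okounkov body of $L$. Suppose first that $\pi^*L-tE$ is big. The graded series $(\cF_E^{kt}R_k)_k$ then has a convex Okounkov body $\Delta^t\subset\Delta$ of volume $\vol(\pi^*L-tE)/n!$ (see \cite{LM,BC}), and $\dim\cF_E^{kt}R_k$ is at most the number of lattice points in $k\Delta^t$.

The unit cubes centered at these lattice points lie in the $\sqrt n$-neighborhood of $k\Delta^t$. By Steiner's formula and the monotonicity of mixed volumes, their number is at most $k^n\vol(\Delta^t)+Ck^{n-1}$, with $C$ depending only on $\Delta$. Since $\dim R_k=k^nL^n/n!+O(k^{n-1})$, the estimate follows. For the remaining values of $t$, use the monotonicity of the filtration and the continuity of the volume.
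\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The last assertion is Lemma \ref{jets}. To prove \eqref{key}, let $0\le D\sim_{\mathbb Q}L$ and $\tau=\lct(D)$. We must show that $\nu(X)\le n(n+1)^{n+1}\tau$. Since $\nu(X)\le n^n$, we may assume that $(n+1)\tau<1$. Fix a smooth point $x\notin\mathrm{Supp}\,D$ and a rational number $a$ with
$$(n+1)\tau<a<1.$$
For $k$ sufficiently divisible, $akD$ is the divisor of a section $\sigma\in R_{ak}$. Consider the subspaces
$$U_1=\cF_x^{(n+1)k}R_k,\qquad U_2=\sigma\cdot R_{(1-a)k},\qquad U=U_1+U_2$$
of $R_k$. We estimate the codimension of $U$ from both sides.

Since $\sigma(x)\ne0$, multiplication by $\sigma$ gives an isomorphism
$$R_{(1-a)k}\big/\cF_x^{(n+1)k}R_{(1-a)k}\cong U/U_1.$$
The left side surjects onto $R_{(1-a)k}/\cF_x^{(n+1)(1-a)k}R_{(1-a)k}$. Applying \eqref{nulimit} in degrees $k$ and $(1-a)k$, we obtain
\begin{equation}\label{upper}
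\limsup_{k\to\infty}\frac{n!}{k^n}\codim U\le\big(1-(1-a)^n\big)\,\nu_x(n+1)\le na(n+1)^n.
\end{equation}

Let $\fa_i$ be the base ideal of $U_i$. We have $\fa_1\subset\fm_x^{(n+1)k}$ and $\fa_2\subset\cO_X(-akD)$. If $U_1\neq 0$, then
\begin{equation}\label{twolct}
\lct(\fa_1)\le\frac{n}{(n+1)k},\qquad \lct(\fa_2)\le\frac{\tau}{ak}<\frac1{(n+1)k},
\end{equation}
and Lemma \ref{sum} gives $\lct(\fa_1+\fa_2)<1/k$. If $U_1=0$, the same conclusion follows from the estimate for $\fa_2$ alone. So there is a divisor $E$, depending on $k$, with $U\subset\cF_E^{kA(E)}R_k$. By Lemma \ref{uniform},
\begin{equation}\label{lower}
\codim U\ge\frac{k^n}{n!}\,\nu(X)-C_Xk^{n-1}.
\end{equation}
Comparing \eqref{upper} and \eqref{lower} gives $\nu(X)\le na(n+1)^n$. Letting $a$ decrease to $(n+1)\tau$ proves \eqref{key}.

It remains to compare $\nu$ with $\mathbb W$. Write $A=A(E)$. Restricting the integral to $[0,A]$ shows that $\mathbb W(X)\ge\nu(X)$. For the other inequality, let $b>1$ be rational and $k$ sufficiently divisible. Multiplication by a section of $(b-1)kL$ with $\ord_E=0$ embeds $R_k/\cF_E^{bkA}R_k$ into $R_{bk}/\cF_E^{bkA}R_{bk}$. Hence $\nu_E(bA)\le b^n\nu_E(A)$. Taking $s=n/A$ and integrating by parts, we find
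$$\mathbb W(X)\le e^n\int_0^\infty e^{-u}\,\nu_E(uA/n)\,du\le e^n\nu_E(A)\int_0^\infty e^{-u}\Big(1+\frac{u^n}{n^n}\Big)du\le 2e^n\nu_E(A).$$
Now take the infimum over $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
(1) Let $m=n(n+1)/2$. By Theorem \ref{known}(1), $mL=K_X+(m+1)L$ is base point free. Theorem \ref{main2} gives
\begin{equation}\label{const}
\alpha(X)^{-1}\le n(n+1)^{n+1}m^n=2^{-n}n^{n+1}(n+1)^{2n+1}\le(n+1)^{3n}.
\end{equation}
The last step is the inequality $n^{n+1}\le2^n(n+1)^{n-1}$. It follows from $n^2\le2^n$ when $n\ne3$, and it reads $81\le128$ when $n=3$.

If $t^n<L^n$, counting jets at a point $x$ produces $0\le D\sim_{\mathbb Q}L$ with $\mult_xD\ge t$, and then $\lct(D)\le n/t$. Therefore
\begin{equation}\label{alphavol}
L^n\le \big(n/\alpha(X)\big)^n.
\end{equation}
The degree bound follows from \eqref{const} and \eqref{alphavol}.

(2) Let $X_0$ be a point and $H_0=0$. Define inductively
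$$X_j=\mathbb P_{X_{j-1}}\big(\cO\oplus\cO\oplus\cO(2H_{j-1})\big),\qquad H_j=\cO_{X_j}(1),$$
where $\mathbb P$ denotes the space of one-dimensional quotients. Then $\dim X_j=2j$. Omitting pullbacks, we see by induction that $H_j$ is base point free, that $H_1+\dots+H_j$ is ample, and that
$$-K_{X_j}=3H_j-2H_{j-1}-K_{X_{j-1}}=3H_j+H_{j-1}+\dots+H_1.$$
So $X_j$ is Fano. Moreover $H_j^{2j}=(2H_{j-1})^{2j-2}$, which gives $H_j^{2j}=2^{j(j-1)}$. Hence
$$(-K_{X_j})^{2j}\ge9^j\,2^{j(j-1)}\ge2^{j^2+2j}.$$
Take $X=X_j$ if $n=2j$, and $X=X_j\times\mathbb P^1$ if $n=2j+1$. In both cases the degree is at least $2^{n^2/4}$. The bound for $\alpha(X)$ follows from \eqref{alphavol}.
\end{proof}

The proof uses neither rational curves nor any earlier boundedness theorem. Better freeness results improve the constants directly. For example, Ghidelli-Lacini \cite{GL} allow $m=O(n\log\log n)$, which gives $\alpha(X)\ge n^{-(2+o(1))n}$ and $V_n\le n^{(2+o(1))n^2}$.

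\begin{proof}[Proof of Corollary \ref{main3}]
(1) By \cite{T}, for a K\"ahler form $\omega_0\in c_1(X)$ the equation $Ric(\omega)=t\omega+(1-t)\omega_0$ is solvable for $0\le t<\min\{1,(n+1)\alpha(X)/n\}$. Take $t=(n+1)^{-3n}$.

(2) Let $m=n(n+1)/2$. By Kodaira vanishing, $nmL$ is $0$-regular with respect to $mL$. So $H=(n+1)mL$ is very ample \cite[Example 1.8.22]{La}. Let $Y_j\subset X$ be a general linear section of dimension $j$, and let $Y_{-1}=\emptyset$. For $1\le j\le n$, the number of singular members of a Lefschetz pencil on $Y_j$ is
$$d_j=c_j(J^1H)=(-1)^j\big(\chi(Y_j)-2\chi(Y_{j-1})+\chi(Y_{j-2})\big).$$
Here $J^1H$ is the bundle of $1$-jets of $H|_{Y_j}$ and $\chi$ is the topological Euler characteristic. By Poincar\'e duality and the Lefschetz hyperplane theorem,
\begin{align*}
d_j&=\big(b_j(Y_j)-b_{j-2}(X)\big)+2\big(b_{j-1}(Y_{j-1})-b_{j-1}(X)\big)+\big(b_{j-2}(Y_{j-2})-b_{j-2}(X)\big)\\
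&\ge b_j(X)-b_{j-2}(X).
\end{align*}
The bundle $J^1H$ is globally generated, so $c_j\le c_1^j$ by \cite[Corollary 2.6]{DPS}. Its first Chern class is the restriction of $K_X+(n+1)H$, and thus $d_j\le(n+1)^jH^n$. For $j\le n$ we conclude that
$$b_j(X)\le\sum_{i=0}^n(n+1)^iH^n\le2(n+1)^{2n}m^nL^n\le(n+1)^{4n}L^n.$$
Now apply Theorem \ref{main1} and Poincar\'e duality.

(3) We use the standard facts that $R\ge0$, that $R+\Delta f=n$, and that $R+|\nabla f|^2=f$ after adding a constant to $f$. Let $p$ be a minimum point and $q$ a maximum point of $f$. We claim that $f(q)\le n(n+1)^{3n}$. If $f$ is constant then $f=n$, so assume that it is not.

The vector field $\xi=(2\nabla f)^{1,0}$ is holomorphic. At a critical point of $f$ its linearization is $2\nabla^2f$, whose complex trace is $\Delta f=n-f$. The Killing field $J\nabla f$ generates a compact torus. Hence $\xi$ acts diagonalizably on $R_m$, and there are holomorphic coordinates centered at $p$ in which
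$$\xi=\sum_iw_iz_i\partial_{z_i},\qquad w_i\ge0,\qquad\sum_iw_i=n-f(p).$$
Choose an eigensection $s\in R_m$ with $s(q)\ne0$. Evaluating its Lie derivative at $q$ shows that the eigenvalue is $-m(n-f(q))$. Writing $s=\psi\,(\partial_{z_1}\wedge\dots\wedge\partial_{z_n})^{m}$ near $p$, we get
$$\xi\psi=m\big(f(q)-f(p)\big)\psi.$$
So the monomial valuation with weights $w_i$ takes the value $f(q)-f(p)$ on $m^{-1}\mathrm{div}(s)$. Its log discrepancy is $\sum w_i$. Therefore
$$\alpha(X)\big(f(q)-f(p)\big)\le n-f(p).$$
Since $f(p)\ge0$, Theorem \ref{main1} gives the claim. Finally, $f(x)\ge\frac14(d(x,p)-10n)_+^2$ by \cite[Lemma 2.1]{HM}, and the diameter bound follows.
\end{proof}

\section{Generalizations}

Inequality \eqref{key} holds for all $\mathbb Q$-Fano varieties, so in the singular case only Lemma \ref{jets} has to be replaced. We measure the singularities by their normalized volumes, in the form given by Liu \cite[Theorem 27]{Liu}.

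\begin{definition}
For a klt point $z\in X$, let $\widehat{\vol}(z,X)=\inf_{\fd}\lct_z(\fd)^n\,e(\fd)$, where $\fd$ runs over the $\fm_z$-primary ideals and $e$ is the Hilbert-Samuel multiplicity. We denote by $\mathcal{QF}(n,r,\theta)$ the set of $n$-dimensional $\mathbb Q$-Fano varieties $X$ such that $rK_X$ is Cartier and $\widehat{\vol}(z,X)\ge\theta n^n$ for all $z\in X$.
\end{definition}

For instance, if $X$ has quotient singularities with local groups of order at most $N$, one may take $\theta=1/N$. The set $\mathcal{QF}(n,r,\theta)$ is bounded by \cite{B1}. The next proposition gives explicit estimates for it.

\begin{proposition}
Every $X\in\mathcal{QF}(n,r,\theta)$ satisfies
$$\alpha(X)\ge\theta\,r^{-n}(n+1)^{-3n-2},\qquad(-K_X)^n\le\theta^{-n}r^{n^2}(n+1)^{3n^2+3n}.$$
\end{proposition}

\begin{proof}
Let $L=-K_X$ and $m=rn(n+1)/2$. Koll\'ar's version of the Angehrn-Siu theorem \cite[Theorem 5.8]{K2} says that a Cartier divisor $K_X+M$ on a projective klt variety is base point free if $M$ is an ample $\mathbb Q$-divisor with $M^d\cdot W>\binom{n+1}2^d$ for all subvarieties $W$ of dimension $d>0$. Since $L^d\cdot W\ge r^{-d}$, this applies to $M=(m+1)L$. So $mL$ is base point free.

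Fix a divisor $E$ over $X$, a closed point $z$ in its center, and a rational number $0<\epsilon<1/m$. The Seshadri constant of $L$ at $z$ is at least $1/m$. Serre vanishing on the blow-up of $\fm_z$ then shows that $R_k\to\cO_{X,z}/\fm_z^{\epsilon k}$ is surjective for $k$ large and divisible. Put
$$\fa_t=\{\psi\in\cO_{X,z}~|~\ord_E\psi\ge tA(E)\},\qquad \fd_k=\sum_{i=0}^k\fa_i\,\fm_z^{\lceil\epsilon(k-i)\rceil}.$$
The $\fd_k$ form a graded sequence of $\fm_z$-primary ideals, and
$$\fa_k+\fm_z^{\lceil\epsilon k\rceil}\subset\fd_k\subset\fa_{k/2}+\fm_z^{\lceil\epsilon k/2\rceil}.$$

Lemma \ref{sum}, applied to the identity morphism in degree zero, says that $\lct_z$ is subadditive. Since $\fm_z$ has a reduction generated by $n$ elements, this gives $\lct_z(\fm_z)\le n$. The second inclusion then gives $\lct_z(\fd_k)\le(2+2n/\epsilon)/k$.

By the first inclusion, $R_k/\cF_E^{kA(E)}R_k$ surjects onto $\cO_{X,z}/\fd_k$ for $k$ large and divisible. Using the equality of volume and multiplicity for graded sequences \cite[Theorem 3.8]{LM}, we obtain
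$$\nu_E(A(E))\ge\lim_{k\to\infty}\frac{n!}{k^n}\dim(\cO_{X,z}/\fd_k)=\lim_{k\to\infty}\frac{e(\fd_k)}{k^n}\ge\frac{\theta n^n}{(2+2n/\epsilon)^n}.$$
Letting $\epsilon\to1/m$ gives $\nu(X)\ge\theta(2m+2)^{-n}\ge\theta r^{-n}(n+1)^{-2n}$. The proposition follows from \eqref{key} and from \eqref{alphavol}, whose proof applies at any smooth point of $X$.
\end{proof}

The method also works over a base. Birkar \cite{B2} proved that the fibers of an $\epsilon$-log canonical Fano fibration over a curve have multiplicities bounded in terms of $\epsilon$ and the dimension. For a smooth total space we obtain a singly exponential bound.

\begin{proposition}
Let $X$ be a projective manifold of dimension $n\ge2$, and let $\phi:X\to Z$ be a morphism onto a smooth curve, with connected fibers and with $-K_X$ relatively ample. Then every fiber $F=\phi^*p$ satisfies $\lct(F)\ge(n+1)^{-3n}$. In particular, each component of $F$ has multiplicity at most $(n+1)^{3n}$.
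\end{proposition}

\begin{proof}
Let $m=n(n+1)/2$, and now let $R_k$ be the stalk of $\phi_*\cO_X(-kK_X)$ at $p$. Choose an ample divisor $B$ on $Z$ such that $M=-K_X+\phi^*B$ is ample. By Theorem \ref{known}(1), the ample divisor $K_X+(m+1)M=mM+\phi^*B$ is base point free. So $M+\phi^*B$ has Seshadri constant at least $1/m$ at every point. The bundle $K_X+(k+1)(M+\phi^*B)$ is isomorphic to $-kK_X$ near $F$. Thus Theorem \ref{known}(2) shows that \eqref{jetcount} holds for every $z\in F$.

The general fiber of $\phi$ is rationally connected \cite{KMM}, so $\phi$ has a section \cite{GHS}. The section meets $F$ at a point $x$ with $\mult_xF=1$. Let $\tau=\lct(F)$. We may assume that $(n+1)\tau<1$, and we fix a rational number $a\in((n+1)\tau,1)$. For a local parameter $t$ at $p$ and $k$ sufficiently divisible, set
$$U_1=\cF_x^{(n+1)k}R_k,\qquad U_2=t^{ak}R_k,\qquad U=U_1+U_2.$$
Then $U/U_1\cong R_k/\cF_x^{(n+1-a)k}R_k$, and therefore
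$$\codim U\le\dim\big(\fm_x^{(n+1-a)k}/\fm_x^{(n+1)k}\big)\le na(n+1)^{n-1}\frac{k^n}{n!}+O(k^{n-1}).$$

The base ideals of $U_1$ and $U_2$ are defined near $F$, and they satisfy \eqref{twolct} along $F$. By Lemma \ref{sum} and Theorem \ref{known}(3), there is a point $z\in F$ with $U\subset\cF_z^kR_k$. Comparing with \eqref{jetcount} and letting $k\to\infty$, we get $m^{-n}\le na(n+1)^{n-1}$. Hence $\tau^{-1}\le n(n+1)^nm^n$, which is at most $(n+1)^{3n}$ by the computation in \eqref{const}.
\end{proof}

\end{document}
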